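\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ima}{\mathrm{i}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\dA}{\mathrm{dA}}
\newcommand{\Nop}{\mathrm{N}}
\newcommand{\Sop}{\mathrm{S}}
\newcommand{\Bsp}{\mathrm{B}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Ordo}{\mathrm{O}}
\newcommand{\ordo}{\mathrm{o}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
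\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[The two phase transitions of the universal spectrum]
{The two phase transitions of the universal integral means spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The universal integral means spectrum $\Bsp(t)$ of bounded conformal mappings
equals $|t|-1$ for real $t$ with $|t|\ge2$. We determine how it departs from
these two half-lines. Kraetzer's parabola $t^2/4$ predicts an excess of
$\eps^2/4$ at distance $\eps$ from either endpoint. We prove that at $t=-2$ the
excess lies between $\e^{-C/\eps}$ and $\e^{-c/\eps}$, so that the phase
transition at Brennan's exponent has infinite order. At $t=2$ the excess is
asymptotic to $\eps^2/(4\pi\cc^2)$, where $\cc\,n^2\log n$ is the leading term
in the least cost of draining an $n\times n$ grid by a river network, with cost
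per unit length equal to the square root of the flux. The coefficient
$1/(4\pi\cc^2)$ lies strictly between $1/10$ and $1/4$. As a consequence, we
obtain the behavior of the universal dimension spectrum of harmonic measure at
both ends of its range.
\end{abstract}

\maketitle

\section{Overview}

The universal integral means spectrum $\Bsp(t)$ records how large the
distortion of a conformal mapping can be on average. Near $t=0$ it is tied to
asymptotic variance. Debnath and Hedenmalm \cite{DH} study that variance and its
Schwarzian analogue, and note that the extremal shapes for the latter are
unknown. The other two distinguished real parameters are the phase transitions
$t=\pm2$, beyond which the spectrum is linear. For thirty years the spectrum
was expected to be $t^2/4$ in between. This is now known to be false, which
reopens the question of what happens at the transitions. We find the order of
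each of them, together with domains which realize it.

Section \ref{sec:intro} contains the background and the statements. In Section
\ref{sec:defect}, we return to the count of critical points which settled
Brennan's conjecture, and retain a positive remainder term. We also classify the
mappings for which the remainder vanishes. In Section \ref{sec:left}, a stopping
time argument turns these facts into an exponentially small upper bound for the
excess at $t=-2$. A slit which repeatedly grows very short side branches gives
a lower bound of the same type. Section \ref{sec:right} treats $t=2$, and does
not depend on the two sections before it. There we pass from the Green lines of
an arbitrary simply connected domain to a branched transport network, and back
from a network to a domain made of thin channels, with no loss in the leading
constant. Finally, in Section \ref{sec:constant}, we estimate the constant of
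the transport problem. Kraetzer's coefficient $1/4$ would require nearly every
river basin to be a disk, and we show that this cannot happen.

\section{Introduction}\label{sec:intro}

\subsection{Basic notation}
The unit disk, the unit circle, and the upper half-plane are $\D$, $\T$, and
$\Hp$. For $z=x+\ima y$ we put $\dA=\pi^{-1}\diff x\,\diff y$ and
$\diff s=|\diff z|/(2\pi)$. The Lebesgue area of a planar set $E$ is $|E|$, and
an area integral written without a differential is taken with respect to
Lebesgue area. For an interval, $|I|$ is the length. The hyperbolic metric has
curvature $-1$. The letters $c,C$ stand for positive constants which may change
from line to line.

The class $\mathscr S$ consists of the univalent $\vp:\D\to\C$ with $\vp(0)=0$
and $\vp'(0)=1$. We write $\Nop(\vp)=\vp''/\vp'$ for the nonlinearity and
$\Sop(\vp)$ for the Schwarzian derivative. We use freely Koebe's distortion
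theorems, the compactness of $\mathscr S$, and the Kraus bound
$(1-|z|^2)^2|\Sop(\vp)|\le6$; see \cite{Pom}. For $f$ univalent in $\Hp$, the
Koebe--Bieberbach inequality reads
\begin{equation}\label{eq:KB}
|1+\ima y\,\Nop(f)(z)|\le2 .
\end{equation}

\subsection{The universal integral means spectrum}
For a univalent $\vp:\D\to\C$ and $t\in\R$, let
\[
\beta_\vp(t):=\limsup_{r\to1^-}
\frac{\log\int_\T|\vp'(r\zeta)|^t\,\diff s(\zeta)}{\log\frac1{1-r}} .
\]
The integral means increase with $r$, and therefore
\begin{equation}\label{eq:beta}
\beta_\vp(t)=\inf\Big\{b>0:\ \int_\D|\vp'|^t(1-|z|^2)^{b-1}\dA<+\infty\Big\}.
\end{equation}
The \emph{universal integral means spectrum} $\Bsp(t)$ is the supremum of
$\beta_\vp(t)$ over all bounded univalent $\vp$. It is convex, and it is
classical that $\Bsp(t)\ge|t|-1$, with equality for $t\ge2$.

Jones and Makarov \cite{JM} proved that $\Bsp(2-\eps)=1-\eps+\Ordo(\eps^2)$.
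Baranov and Hedenmalm \cite{BH} treated complex parameters near $2$. On the
negative side, Carleson and Makarov \cite{CM} showed that $\Bsp(t)=|t|-1$ on a
half-line, which cannot extend past $t=-2$. Brennan's conjecture says that it
reaches $-2$, and Kraetzer \cite{Kr} conjectured that $\Bsp(t)=t^2/4$ for
$|t|\le2$. Two preprints by OpenAI prove Brennan's conjecture \cite{OAI1} and
disprove Kraetzer's, by showing that $\Bsp(-1)<1/4$ \cite{OAI2}. Their count of
critical points, also called \emph{folding}, was developed further by Binder,
Ivrii, Prause, and Smirnov \cite{BIPS}. Hedenmalm \cite{Hed26} used it to show
that the maximal asymptotic variance of $\log\vp'$ is less than $1$.

An inequality $\Bsp(t)\le t^2/4$, even a strict one, bounds the excess over
$|t|-1$ at distance $\eps$ from $\pm2$ only by $\eps^2/4$. We know of no earlier
determination of the order of the excess at $-2$, or of its coefficient at $2$.

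\subsection{The transition at Brennan's exponent}

\begin{thm}\label{thm:A}
There is an absolute constant $c>0$ such that, as $\eps\to0^+$,
\[
4^{-(1+\ordo(1))/\eps}\le\Bsp(-2+\eps)-(1-\eps)\le\e^{-c/\eps}.
\]
The upper bound holds for unbounded univalent functions as well.
\end{thm}

Thus the spectrum leaves the line $|t|-1$ exactly at $t=-2$, with contact of
infinite order.

\subsection{Drainage networks and the transition at $t=2$}

\begin{defn}
A \emph{drainage network} of size $n$ is a finite rooted tree with binary
branching, whose vertices are given positions in the plane. There is one leaf at
each point of $\{0,\dots,n-1\}^2$, and the root is at the origin. The edges are
straight segments, which may cross or have length zero. The \emph{flux} $m_e$ of
an edge $e$ is the number of leaves upstream of it. The \emph{cost} of the
network is $\sum_e\sqrt{m_e}\,\mathrm{length}(e)$, and $E(n)$ is the infimum of
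the cost. The \emph{drainage constant} is
\[
\cc:=\inf_{n\ge2}\frac{E(n)}{n^2\log n}.
\]
\end{defn}

This is Gilbert's problem \cite{Gil} with the exponent $\frac12$, which is the
critical one for branched transport in the plane \cite{BCM}. The same exponent
defines the optimal channel networks of hydrology \cite{RR}.

\begin{prop}\label{prop:limit}
We have $E(n)=(\cc+\ordo(1))\,n^2\log n$ as $n\to+\infty$.
\end{prop}

\begin{proof}
Put $E_1(n):=E(n)/n^2$. Draining blocks of side $n$ to their corners, and then
draining the corners, gives $E_1(nn')\le E_1(n)+E_1(n')$. Deleting leaves shows
that $E$ is nondecreasing. Fix $n$ and $M$. For every large $N$ there are
integers $k$ and $q\in[M,nM]$ with $N\le qn^k\le(1+1/M)N$. Hence
$E_1(N)\le(1+1/M)^2(kE_1(n)+E_1(q))$, and the assertion follows.
\end{proof}

\begin{thm}\label{thm:B}
As $\eps\to0^+$, we have
\[
\Bsp(2-\eps)=1-\eps+\frac{\eps^2}{4\pi\cc^2}+\ordo(\eps^2).
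\]
\end{thm}

\begin{thm}\label{thm:C}
The drainage constant satisfies
$\dfrac1{\sqrt\pi}<\cc\le\dfrac{\sqrt6}{4\log2}$. Equivalently,
\[
0.1019\ldots=\frac{2(\log2)^2}{3\pi}\le\frac1{4\pi\cc^2}<\frac14 .
\]
\end{thm}

\begin{rem}
The origin of the square root is easy to see. Let a channel of width $\omega$
give access to a region of area $m$. Per unit length, the channel occupies the
area $\omega$, and it adds $\pi/\omega$ to the hyperbolic distance of every
point of the region. The minimum of $\omega+\lambda\pi m/\omega$ is
$2\sqrt{\pi\lambda m}$. Drainage plays a role at $t=2$ like the one which
hyperbolic zero packing plays for asymptotic variance at small dilatation
\cite{Hed20}. We do not obtain a closed form for $\cc$, nor the best constant in
the exponent of Theorem \ref{thm:A}.
\end{rem}

\subsection{The dimension spectrum of harmonic measure}
Let $\mathrm F(\alpha)$, $\alpha\ge\frac12$, be the universal dimension spectrum
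of harmonic measure for simply connected domains \cite{Mak}. It is the largest
exponent for which a boundary can carry $r^{-\mathrm F(\alpha)+\ordo(1)}$
disjoint disks of radius $r$ and harmonic measure at least
$r^{\alpha+\ordo(1)}$. Makarov \cite{Mak} proved that
\begin{equation}\label{eq:Leg}
\mathrm F(\alpha)=\inf_{t\in\R}\big\{t+\alpha(\Bsp(t)+1-t)\big\}.
\end{equation}
Kraetzer's conjecture corresponds to $\mathrm F(\alpha)=2-1/\alpha$.

\begin{cor}
As $\alpha\to+\infty$, we have
$\mathrm F(\alpha)=2-(\pi\cc^2+\ordo(1))/\alpha$, where $\pi\cc^2>1$. As
$\alpha\to\frac12^+$, we have
\[
4\big(\alpha-\tfrac12\big)-\mathrm F(\alpha)\asymp
\frac{\alpha-\frac12}{|\log(\alpha-\frac12)|}.
\]
\end{cor}

\begin{proof}
Put $\gamma_\pm(\eps):=\Bsp(\pm(2-\eps))-(1-\eps)$. These convex functions
vanish for $\eps\le0$, so $\gamma_\pm(\eps)/\eps$ increases for $\eps>0$. With
$u:=2\alpha-1$, formula \eqref{eq:Leg} gives
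\[
2-\mathrm F(\alpha)=\sup_\eps\{\eps-\alpha\gamma_+(\eps)\},\qquad
2u-\mathrm F(\alpha)=\sup_\eps\{\eps u-\alpha\gamma_-(\eps)\}.
\]
In the first supremum only $\eps=\Ordo(1/\alpha)$ contributes, and Theorem
\ref{thm:B} applies. In the second only $\eps\le C/|\log u|$ contributes, by the
lower bound in Theorem \ref{thm:A}. The upper bound in that theorem shows that
$\eps=c/(2|\log u|)$ gives a value of the asserted size.
\end{proof}

\section{The folding defect}\label{sec:defect}

\subsection{Counting critical points with a remainder}
For $\vp\in\mathscr S$, put
\[
J(z):=1-\big|\,|z|^2+(1-|z|^2)\,z\,\Nop(\vp)(z)\big|^2,\qquad J_+:=\max\{J,0\}.
\]
The integral of $|\vp'|^{-2}$ over $\D$ diverges for the Koebe function. The
next proposition shows that such divergence cannot come from points where $J$ is
bounded below by a positive constant. The critical point map, and the comparison
of maxima with saddles, are the method of \cite{OAI1}; see also
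\cite{BIPS,Hed26}. Strict inequality was first drawn from that method in
\cite{OAI2}. We give a full proof of the form which we need.

\begin{prop}\label{prop:defect}
There is an absolute constant $C$ such that
\[
\int_\D|\vp'|^{-2}J_+^4\,\dA\le C,\qquad\vp\in\mathscr S.
\]
\end{prop}

\begin{proof}
By dilation and Fatou's lemma, we may assume that $\vp$ is univalent in a
neighborhood of $\bar\D$.

{\sc Step I}: \emph{The signed integral is bounded above}. Write
$h:=1/\vp'=\sum h_nz^n$. Then
$|\vp'|^{-2}J=|h|^2-\big||z|^2h-(1-|z|^2)zh'\big|^2$. By orthogonality,
\begin{align*}
\int_\D|\vp'|^{-2}J\,\dA
&=\sum_{n=0}^{+\infty}|h_n|^2\int_0^1r^n\big\{1-(1-(n+1)(1-r))^2\big\}\diff r\\
&=\sum_{n=0}^{+\infty}\frac{4|h_n|^2}{(n+2)(n+3)}
\le4\int_\D|h|^2(1-|z|^2)\,\dA\le C\int_\D|\vp'|^{-1}\dA .
\end{align*}
The last integral is bounded, by an argument of Pommerenke. The function
$u:=(\vp')^{-1/2}=\sum u_nz^n$ solves $u''=-\frac12\Sop(\vp)u$, so that
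\[
\sum_n\frac{24n(n-1)}{(n+2)(n+3)}\,\frac{|u_n|^2}{n+1}
=\int_\D|u''|^2(1-|z|^2)^4\dA\le9\sum_n\frac{|u_n|^2}{n+1}.
\]
The first fraction is at least $10$ for $n\ge6$, and $u_0,\dots,u_5$ are bounded
on $\mathscr S$. Hence $\int_\D|u|^2\dA\le C$.

{\sc Step II}: \emph{The count}. For $w\in\C\setminus\vp(\T)$, let
\[
V_w(z):=\frac{(1-|z|^2)^2}{|\vp(z)-w|^2},\qquad
G(z):=\vp(z)+\frac{1-|z|^2}{2\bar z}\,\vp'(z).
\]
The function $V_w$ vanishes on $\T$, and by univalence it has at most one pole
in $\D$. Its logarithm $v$ is superharmonic, and away from the pole
\[
\partial\bar\partial v=-\frac2{(1-|z|^2)^2},\qquad
\partial v=-\frac{2\bar z\,(G(z)-w)}{(1-|z|^2)(\vp(z)-w)} .
\]
The origin is not a critical point. The critical points of $v$ are therefore the
solutions of $G(z)=w$, and at such a point $V_w=4|z|^2/|\vp'|^2$. Differentiation
gives
\[
|\bar\partial G|^2=\frac{|\vp'|^2}{4|z|^4},\qquad
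|\partial G|^2=(1-J)\,|\bar\partial G|^2 .
\]
At a critical point, then, $|\partial^2v|=\sqrt{1-J}\,|\partial\bar\partial v|$.
The point is a nondegenerate maximum if $J>0$ and a saddle if $J<0$. For bounded
Borel functions $\Psi$, the area formula gives
\begin{equation}\label{eq:area}
\int_\C\sum_{G(z)=w}\Psi(z)\sgn J(z)\,V_w(z)^2\,\dA(w)
=4\int_\D|\vp'|^{-2}J\Psi\,\dA .
\end{equation}
By Sard's theorem, for almost every $w$ the critical points are nondegenerate.
They are then finite in number, as $G=\vp$ on $\T$ and $G\to\infty$ at $0$. For
a regular value $\lambda>0$, the components of $\{V_w\ge\lambda\}$ are compact,
and they have no holes, by the minimum principle. In each of them, the number of
maxima and poles exceeds the number of saddles by one. Let $\nu_w(\lambda)$ be
the number of components without a pole. Since there is at most one pole,
$\nu_w(\lambda)$ equals the number of maxima minus the number of saddles above
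the level $\lambda$. Thus
\begin{equation}\label{eq:count}
\sum_{G(z)=w}\sgn J(z)\,V_w(z)^2=\int_0^{+\infty}2\lambda\,\nu_w(\lambda)\,\diff\lambda .
\end{equation}

{\sc Step III}: \emph{Every maximum contributes}. Let $z_0$ be a maximum, put
$J_0:=J(z_0)\in(0,1]$, and use the coordinate $\zeta=(z-z_0)/(1-|z_0|^2)$. The
eigenvalues of the Hessian of $v$ at $\zeta=0$ are
$-4(1\pm\sqrt{1-J_0})\le-2J_0$. We also have
$|\vp(z_0)-w|\ge\frac12(1-|z_0|^2)|\vp'(z_0)|$. By Koebe's theorem and Cauchy's
estimates, the third derivatives of $v$ are therefore bounded on $|\zeta|\le c$,
with absolute constants. So $v$ is strictly concave on a disk
$|\zeta|\le c_1J_0$, and $v\le v(z_0)-c_2J_0^3$ on its boundary. When
$\e^{-c_2J_0^3}V_w(z_0)<\lambda<V_w(z_0)$, the component of $\{V_w\ge\lambda\}$
through $z_0$ lies in this disk. It contains no pole and no other maximum. The
right-hand side of \eqref{eq:count} is thus at least
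$c\sum_{G(z)=w}J_+^3V_w^2$. We integrate in $w$, and apply \eqref{eq:area} with
$\Psi=1$ and with $\Psi=J_+^3$. Step I completes the proof.
\end{proof}

\subsection{The half-plane, and mappings without defect}
For $f$ univalent in $\Hp$, put
\[
\mathrm j_f:=1-|1-2\ima y\,\Nop(f)|^2,\qquad
\tau_f:=\re(\ima y\,\Nop(f))=y\,\partial_y\log|f'| .
\]
By \eqref{eq:KB} and Cauchy's estimates, $\mathrm j_f$ is bounded and Lipschitz
in the hyperbolic metric, with absolute constants. Moreover $\tau_f\le1$, so
$y/|f'|$ is nondecreasing in $y$.

\begin{cor}\label{cor:half}
For $f$ univalent in $\Hp$, we have
\[
\int_{[-1,1]\times(0,1]}|f'|^{-2}(\mathrm j_f)_+^4\le C\,|f'(\ima)|^{-2}.
\]
\end{cor}

\begin{proof}
Let $z=M(\zeta):=\ima(1+\zeta)/(1-\zeta)$, and apply Proposition
\ref{prop:defect} to the normalization of $f\circ M$. In the given box we have
$|M'|\asymp1$, $\Nop(M)=\Ordo(1)$, $1-|\zeta|^2\asymp y$, and
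\[
(1-|\zeta|^2)\,\zeta M'(\zeta)=-2\ima y\,\frac{z-\ima}{\bar z-\ima}
=-2\ima y\,(1+\Ordo(y)).
\]
Hence $J(\zeta)=\mathrm j_f(z)+\Ordo(y)$. The error is harmless, as
$y^2|f'|^{-2}\le C|f'(\ima)|^{-2}$ in the box.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $f$ be univalent in $\Hp$, with $\mathrm j_f\le0$ throughout. Then either
$\tau_f\le0$ throughout, or $\tau_f(z)=y^2/|z-a|^2$ for some $a\in\R$.
\end{lem}

\begin{proof}
We may assume that $N:=\Nop(f)\not\equiv0$. The meromorphic function
$\Phi:=z-1/N$ satisfies $\mathrm j_f=-4y|N|^2\im\Phi$. Hence $\im\Phi\ge0$, and
$\Phi$ has no poles. If $\Phi$ is a real constant $a$, then $N=1/(z-a)$, which
gives the second alternative. Otherwise $\Phi$ maps $\Hp$ into itself, and it
has no fixed point because $N$ is finite. By the Denjoy--Wolff and
Julia--Carath\'eodory theorems (see \cite{Sha}), either $\im\Phi\ge y$
throughout, or $\Phi$ has a boundary fixed point $a\in\R$ with angular
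derivative in $(0,1]$. The first case says that $\tau_f\le0$. In the second
case, $1/(\ima yN(a+\ima y))$ tends to a number in $[0,1)$ as $y\to0^+$, which
contradicts \eqref{eq:KB}.
\end{proof}

The second alternative is the slit mapping $(z-a)^2$. Thus a mapping without
defect has at most one tip, and it takes a definite defect to create a new one.

\section{The transition at $t=-2$}\label{sec:left}

\subsection{Good and bad intervals}
Fix $f$ univalent in $\Hp$. For a dyadic interval $I$ with midpoint $x_I$, put
\[
z_I:=x_I+\ima|I|,\qquad\mu_I:=|I|^2/|f'(z_I)|^2 .
\]
Since $y/|f'|$ is nondecreasing in $y$, Koebe's theorem gives
\begin{equation}\label{eq:mono}
\mu_{I'}\le C\mu_I,\qquad I'\subset I.
\end{equation}
We call $I$ \emph{good} if $\mathrm j_f\le\eta_0$ in the hyperbolic disk of
radius $1/\eta_0$ about $z_I$, and \emph{bad} otherwise. By Lemma
\ref{lem:rigid}, affine invariance, and compactness, we can fix the absolute
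constant $\eta_0>0$ so that the following holds for every good $I$. On the
rectangle
\[
R_I:=\{|x-x_I|\le10|I|,\ \ |I|/2\le y\le|I|\},
\]
we have
\begin{equation}\label{eq:model}
\text{either}\quad\tau_f\le10^{-3},\qquad\text{or}\quad
\Big|\tau_f-\frac{y^2}{|z-a|^2}\Big|\le10^{-3}\ \text{ for a fixed }a\in\R .
\end{equation}

\begin{lem}\label{lem:pack}
There is an absolute constant $C_0$ such that, for every $I$,
\[
\sum_{I'\subset I,\ I'\text{ bad}}\mu_{I'}\le C_0\,\mu_I .
\]
\end{lem}

\begin{proof}
If $I'$ is bad, the integral of $|f'|^{-2}(\mathrm j_f)_+^4$ over the hyperbolic
disk of radius $1+1/\eta_0$ about $z_{I'}$ is at least $c\mu_{I'}$. These disks
have bounded overlap, and they lie in a box $|x-x_I|\le C|I|$, $y\le C|I|$. We
apply Corollary \ref{cor:half}, rescaled to this box.
\end{proof}

Let $\mathcal T(I)$ consist of the dyadic intervals $I'\subsetneq I$ such that
all dyadic intervals strictly between $I'$ and $I$ are good. The point of the
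next lemma is that the constant does not depend on $k$.

\begin{lem}\label{lem:spine}
For every $I$ and every $k\ge1$, we have
\[
\sum_{I'\in\mathcal T(I),\ |I'|=2^{-k}|I|}\mu_{I'}^{3/4}\le C\mu_I^{3/4}.
\]
\end{lem}

\begin{proof}
Call an interval $L$ \emph{sharp} if $\tau_f(z_L)>1/10$, and \emph{blunt}
otherwise. For a good interval $L$, \eqref{eq:model} has two consequences.

\noindent$(a)$ If $L$ is blunt, then so are its children, and $\tau_f\le1/4$ on
$L\times[|L|/2,|L|]$. Indeed, in the second case of \eqref{eq:model} we have
$|x_L-a|\ge2.98|L|$.

\noindent$(b)$ If $L',L''$ are sharp intervals of length $|L|/2$ with
$z_{L'},z_{L''}\in R_L$, then $|x_{L'}-x_{L''}|\le6|L'|$. Indeed, both midpoints
lie within $3.02|L'|$ of $a$, and their distance is an integer multiple of
$|L'|$.

The family $\mathcal T(I)$ is the union of two trees, rooted at the children of
$I$. We work in one of them. Every member which has children in the tree is
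good. By $(a)$, the parent of a sharp member other than the root is sharp.
Induction and $(b)$ now show that the midpoints of two sharp members of the same
generation are at most six lengths apart. Each generation therefore has at most
$7$ sharp members, and at most $14$ maximal blunt members.

Let $I'$ be a member which lies $j$ generations below a maximal blunt member
$L$. By $(a)$, $\tau_f\le1/4$ on the vertical segment from $z_{I'}$ up to the
height $|L|$. Hence $\mu_{I'}\le C2^{-3j/2}\mu_L$. There are at most $2^j$ such
$I'$ for each $L$. In view of \eqref{eq:mono}, the sum in the lemma is at most
$C\mu_I^{3/4}\big(1+\sum_{j\ge0}2^j2^{-9j/8}\big)$.
\end{proof}

\subsection{The upper bound in Theorem \ref{thm:A}}
Normalize $f$ so that $\mu_{[0,1]}=1$. Let $\mathcal B_0:=\{[0,1]\}$, and let
$\mathcal B_{n+1}$ consist of the bad members of the families $\mathcal T(I)$,
$I\in\mathcal B_n$. Put $r_n:=\sum_{j>n}\sum_{I\in\mathcal B_j}\mu_I$. By Lemma
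\ref{lem:pack}, $r_0\le C_0$ and $r_n\le C_0(r_{n-1}-r_n)$. With
$\theta:=C_0/(1+C_0)<1$, it follows that
\[
\sum_{I\in\mathcal B_n}\mu_I\le C\theta^n .
\]
Next let $0<\sigma<1$. We multiply the estimate of Lemma \ref{lem:spine} by
$2^{-k\sigma}$, sum over $k$, and iterate. This gives, with an absolute constant
$C_1$,
\[
\sum_{I\in\mathcal B_n}\mu_I^{3/4}|I|^\sigma\le(C_1/\sigma)^n .
\]
Put $p:=2-\eps$, $\sigma:=\theta^{1/(4\eps)}$, and $\gamma:=2\eps\sigma$. As
$p/2=(1-2\eps)+2\eps\cdot\frac34$, H\"older's inequality gives
\[
\sum_{I\in\mathcal B_n}\mu_I^{p/2}|I|^\gamma
\le C\big(\theta^{1-2\eps}(C_1/\sigma)^{2\eps}\big)^n
=C\big(\theta^{1/2}(C_1/\theta)^{2\eps}\big)^n .
\]
This is summable in $n$ once $\eps$ is below an absolute constant. Every dyadic
$I'\subsetneq[0,1]$ belongs to $\mathcal T(I)$ for some
$I\in\bigcup_n\mathcal B_n$. By Lemma \ref{lem:spine} and \eqref{eq:mono},
\[
\sum_{I'\in\mathcal T(I)}\mu_{I'}^{p/2}|I'|^\gamma\le
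\frac C\gamma\,\mu_I^{p/2}|I|^\gamma .
\]
Consequently,
\[
\int_{[0,1]\times(0,1]}|f'|^{-p}y^{p+\gamma-2}\asymp
\sum_{I\subset[0,1]}\mu_I^{p/2}|I|^\gamma<+\infty .
\]
Given any univalent $\vp$ on $\D$, we apply this to $f=\vp\circ M$, for finitely
many M\"obius maps $M:\Hp\to\D$ such that the arcs $M((0,1))$ cover $\T$. By
\eqref{eq:beta}, $\beta_\vp(-p)\le p-1+\gamma$. This proves the upper bound, with
$c=\frac14\log\frac1\theta$.\qed

\subsection{The lower bound in Theorem \ref{thm:A}}
We quantify the branching mechanism of Carleson and Makarov \cite{CM}. The
construction is a deterministic conformal snowflake (compare \cite{BS}), in
which the tips lie on the grid of the next generation.

Fix $\Lambda>2$, and then a rational $a\in(0,\frac14)$ with
$2\pi^2a^2/\sin^2\pi a<\Lambda$. Constants may now depend on these two numbers.
Put $p:=2-\eps$ and $s:=a\Lambda^{-1/\eps}$, and choose an integer
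$d\asymp s^{-4}$ with $ad\in\Z$. Define $\xi=a+\Ordo(s^2)$ by
$\cos\pi\xi=\cosh\pi s\,\cos\pi a$. The relation
\[
\cos\pi(P(z)-\xi)=\cosh\pi s\,\cos\pi(z-a)
\]
defines a conformal mapping $P$ of $\Hp$ onto $\Hp$ minus the slits
$\xi+\Z+\ima[0,s]$. It satisfies $P(z+1)=P(z)+1$, $|P(z)-z|\le Cs$, $P(0)=0$,
$P(a)=\xi+\ima s$, and $P'(a)=0$. Differentiation gives
\[
P'(0)^2=1+\frac{\sinh^2\pi s}{\sin^2\pi\xi},\qquad|P''(a)|=\pi\coth\pi s .
\]
For $b\in\{0,a\}$, let $L_b$ be the supremum of $|P(z)P'(z)/(z-b)|$ over
$|z-b|\le1/d$. As $s\to0$, the map $P$ tends to the identity near $0$, and
$(P(a+s\zeta)-\xi)/s\to\sqrt{\zeta^2-1}$ for $|\zeta|<1$. So the quotient
defining $L_b$ is holomorphic for $|z-b|\le s/2$, and is bounded there by a
constant times its value at $b$. By Cauchy's estimates, $L_b$ equals the modulus
of that value times $1+\Ordo(s^3)$. Thus
\[
L_0=1+\frac{\pi^2s^2}{\sin^2\pi a}+\Ordo(s^3),\qquad L_a=\frac as\,(1+\ordo(1)).
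\]
Since $(s/a)^p=\Lambda s^2/a^2$, our choice of $a$ gives, for small $\eps$,
\begin{equation}\label{eq:gain}
L_0^{-p}+L_a^{-p}\ge1+cs^2 .
\end{equation}

Put $P_k(z):=d^{-k}P(d^kz)$ and $H_k:=P_0\circ\dots\circ P_{k-1}$. As
$|P_k(z)-z|\le Csd^{-k}$, the maps $H_k$ converge locally uniformly to a
univalent $H:\Hp\to\Hp$, with
\[
H(z+1)=H(z)+1,\qquad|H(z)-z|\le Cs,\qquad H(z)=H_k\big(d^{-k}H(d^kz)\big).
\]
Let $X_1:=\{a\}$ and $X_{k+1}:=X_k+\{0,ad^{-k}\}$. Then $X_k$ consists of
$2^{k-1}$ distinct points of $[0,1)\cap d^{-k}\Z$. For $x\in X_k$, put
\[
A_k(x):=\sup\Big\{\frac{|H_k'(z)|}{|z-x|}:\ z\in\Hp,\ |z-x|\le d^{-k}\Big\}.
\]
Here $A_1(a)<+\infty$. We have $P_k(x+d^{-k}\zeta)=x+d^{-k}P(\zeta)$, and
$|P(\zeta)|\le1$ when $|\zeta-b|\le1/d$. The chain rule therefore gives
\[
A_{k+1}(x+bd^{-k})\le L_b\,A_k(x),\qquad b\in\{0,a\}.
\]
As $|H(\ima/2)|\le1$, it also gives
$|H'(x+\frac\ima2d^{-k})|\le Cd^{-k}A_k(x)$ for $x\in X_k$. By Koebe's theorem
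and \eqref{eq:gain},
\[
\int_0^1|H'(x+\tfrac\ima2d^{-k})|^{-p}\diff x\ge
c\,d^{k(p-1)}\sum_{x\in X_k}A_k(x)^{-p}\ge c_s\,d^{k(p-1)}(1+cs^2)^k .
\]
The formula $\vp(\e^{2\pi\ima z}):=\e^{2\pi\ima H(z)}$ defines a bounded univalent
function on $\D$, with $|\vp'|\asymp|H'|$ at corresponding points. Hence
\[
\beta_\vp(-p)-(p-1)\ge\frac{\log(1+cs^2)}{\log d}\ge c\,\eps\,\Lambda^{-2/\eps}.
\]
Since $\Lambda>2$ was arbitrary, Theorem \ref{thm:A} is proved.\qed

\section{The transition at $t=2$}\label{sec:right}

\subsection{From Green lines to networks}
Let $\vp$ be bounded and univalent, and put $\Omega:=\vp(\D)$. Let
$g:=-\log|\vp^{-1}|$ be the Green function, extended continuously by $0$ outside
$\Omega$. By Koebe's theorem and \eqref{eq:beta}, the integral
\begin{equation}\label{eq:I}
\mathcal I(\eps,\lambda):=\int_\Omega\dist(\cdot,\partial\Omega)^{-\eps}g^\lambda
\end{equation}
controls the spectrum: $\beta_\vp(2-\eps)\le1-\eps+\lambda$ if it converges, and
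$\beta_\vp(2-\eps)\ge1-\eps+\lambda$ if it diverges. We shall balance the area
of $\Omega$ against the decay of $g$, as Jones and Makarov \cite{JM} do, but we
must not lose any constant factor.

The map $F(z):=\vp(\e^{\ima z})$ is univalent on the cylinder $\Hp/2\pi\Z$, and
$g(F(z))=y$. For $y\le1$, put $\delta(F(z)):=y|F'(z)|$. Then
$\delta\asymp\dist(\cdot,\partial\Omega)$, with absolute constants. All squares
are closed, and we write $g(S):=\max_Sg$.

\begin{lem}\label{lem:kernel}
Let $\eta>0$. There is a compactly supported integrable function $\kappa\ge0$ on
the strip $|\im\sigma|<\pi/2$, with integral at most $1+\eta$ along each
horizontal line, such that $\pi v(0)\le\int\kappa v$ for every subharmonic
$v\ge0$ in the strip.
\end{lem}

\begin{proof}
Fix a small $\eta_1>0$. Average the harmonic measure at $0$ of the rectangle
$(-X,X)\times(-Y,Y)$ uniformly over $X\in[X_0,X_0+1]$ and
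$Y\in[\eta_1,\frac\pi2-\eta_1]$. Each horizontal side has measure at most
$\frac12$. The density on the vertical sides tends to $0$ uniformly as
$X_0\to+\infty$. The average is thus absolutely continuous, and the integrals of
its density along horizontal lines are at most $(\pi-4\eta_1)^{-1}+\ordo(1)$. We
let $\kappa$ be $\pi$ times this density.
\end{proof}

\begin{lem}\label{lem:square}
Let $0<\eta<1$. There are $K,y_0>0$ depending only on $\eta$, and for each
$n\ge2$ a number $\vartheta=\vartheta(\eta,n)>0$, with the following property.
Let $S$ be a square of side $R$, divided into $n^2$ equal squares $S'$. Suppose
that $g(S)\le y_0$, that $g(S')>0$ for each $S'$, and that
$\delta\le\vartheta R$ on $S\cap\Omega$. Then, for every $\lambda>0$,
\[
2\sqrt{\pi\lambda}\,(\cc\log n-8)|S|\le
\lambda\sum_{S'}|S'|\log\frac{g(S)}{g(S')}
+(1+\eta)\int_{S\cap\Omega}\chi_K\Big(\frac\delta{aR}\Big).
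\]
Here $a:=\sqrt{\lambda/\pi}$, and $\chi_K(u):=\min\{1,2K/u\}$ for
$u\ge1/(2Kn)$, while $\chi_K(u):=0$ for smaller $u$.
\end{lem}

\begin{proof}
We scale so that $S=[0,n]^2$. The \emph{patch} at $x+\ima y$ is the set
$\{x+\ima y\e^\sigma:\sigma\in\operatorname{supp}\kappa\}$. Choose $K\ge2$ large,
and then $y_0$ small, so that the following holds at heights up to $y_0$. Patches
embed in the cylinder. If the patches at $x+\ima y$ and $x'+\ima y'$ meet, then
$y/K\le y'\le Ky$ and $|x-x'|\le Ky$, with distance measured modulo $2\pi$. On
the $F$-image of a patch, $\delta$ varies by a factor of at most $K$, and the
image has diameter at most $K\delta$.

{\sc Step I}: \emph{Coalescing particles}. For each $S'$, choose a point of the
cylinder at height $g(S')$ whose image lies in $S'$. We regard the height $y$ as
time, and launch a particle of mass $1$ from each chosen point. Particles move
vertically upward, subject to two rules. A particle is removed as soon as its
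image is within distance $1$ of $\partial S$. If two remaining particles are
within horizontal distance $Ky$, one of them jumps horizontally onto the other,
and they merge, adding their masses. There are at most $3n^2$ launches, jumps,
and removals. The images of the particles stay in $S$, so all particles have
been removed by the time $g(S)$.

Call a height $y$ \emph{regular} if none of these events occurs in $[y/K,Ky]$.
The images of the jumps, and of the motion at irregular heights, have total
length at most $C(K,n)\vartheta$. We take $\vartheta$ so small that this is at
most $1$ and that $K\vartheta n<1$.

We complete the images of the trajectories to a drainage network. Joining the
lower left corner of each $S'$ to its launching point costs at most
$\sqrt2n^2$. Joining the removal points to $\partial S$ costs at most $n^2$.
Going once around $\partial S$ to the origin, and collecting all the mass, costs
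at most $4n^2$. Straightening the edges does not increase the cost. Since
$E(n)\ge\cc n^2\log n$ and $|F'|\diff y=\delta\,\diff y/y$, we obtain
\begin{equation}\label{eq:net}
(\cc\log n-8)n^2\le\int_{\text{regular}}\sum\sqrt m\,\delta\,\frac{\diff y}y .
\end{equation}
The sum runs over the particles present at the height $y$, and $m$ is the mass.

{\sc Step II}: \emph{Splitting the cost}. For $1\le m\le n^2$, we claim that
\[
2\sqrt{\pi\lambda m}\,\delta\le\lambda m+\pi\delta^2\chi_1\Big(\frac\delta{an}\Big).
\]
If $\delta<a/2$, the first term on the right suffices. If $\delta>2an$, the
second term suffices. In between, this is the inequality of the arithmetic and
geometric means. We insert it into \eqref{eq:net}. The first term contributes at
most $\lambda\sum_{S'}\log(g(S)/g(S'))$.

For the second term, apply Lemma \ref{lem:kernel} to
$v(\sigma)=|y\e^\sigma F'(x+\ima y\e^\sigma)|^2$. This bounds $\pi\delta^2$ by
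the area of the image of the patch, weighted by $\kappa$. That image lies in
$S$, and on it $\chi_K(\delta/(an))$ is at least the value of
$\chi_1(\delta/(an))$ at the particle. When we integrate in $\diff y/y$ along one
vertical line, each point receives a total weight of at most $1+\eta$. Finally,
the patches of particles at regular heights on different vertical lines are
disjoint. If they met, both particles would be present at a common height $y$
and within distance $Ky$, contrary to the second rule. The second term therefore
contributes at most $(1+\eta)\int_{S\cap\Omega}\chi_K(\delta/(an))$.
\end{proof}

\subsection{Summation over scales}

\begin{prop}\label{prop:upper}
Let $0<\cc'<\cc$. For all sufficiently small $\lambda>0$, independently of
$\vp$, the integral $\mathcal I(\eps,\lambda)$ converges whenever
$0<\eps<2\cc'\sqrt{\pi\lambda}$.
\end{prop}

\begin{proof}
We shall choose $\eta$ small, then $n=2^b$ large, and finally $\lambda$ small.
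Put
\[
\eps_0:=2\cc'\sqrt{\pi\lambda},\qquad\ell:=\lceil\log_2(1/\lambda)\rceil,\qquad
L:=\ell^2 .
\]
Then $\ell=\ordo(L)$ and $\eps_0L=\ordo(1)$. Let $S_0$ be a dyadic square with
$0<g(S_0)\le y_0$. We claim that
\begin{equation}\label{eq:step}
\sum_{S\not\subset\Omega}|S|\,g(S)^\lambda\le2^{-\eps_0L}\,|S_0|\,g(S_0)^\lambda,
\end{equation}
where $S$ runs over the descendants of $S_0$ of generation $L$.

Scale so that $|S_0|=1$. For $w\in S_0$, let $S_k(w)$ be the descendant of
generation $k$ which contains $w$, and put
$U_k(w):=\lambda\log(g(S_0)/g(S_k(w)))$. This is nondecreasing in $k$. Let $W$
be the union of the descendants of generation $L$ which lie in $\Omega$, and put
\[
\mathcal E:=|W|+\int_{S_0\setminus W}(1-\e^{-U_L}).
\]
The left-hand side of \eqref{eq:step} equals $(1-\mathcal E)g(S_0)^\lambda$. It
suffices to rule out $\mathcal E<\eps_0L\log2$. We assume this inequality, so
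that in particular $\mathcal E=\ordo(1)$.

Consider a descendant $S$ of generation $k\le L-\ell$ and side $R$. Call it
\emph{exceptional} if $U_{k+b}>\eta$ on one of its $n^2$ subsquares, or if
$\delta>\vartheta R$ somewhere in $S$. In the first case,
$|S\cap\{U_L>\eta\}|\ge n^{-2}|S|$. In the second case,
$|S\cap W|\ge c\vartheta^2|S|$, because the squares of generation $L$ have side
at most $\lambda R$. In each generation, the exceptional squares thus have total
area at most $C(\eta,n)\mathcal E=\ordo(1)$.

We add up the inequalities of Lemma \ref{lem:square} over all nonexceptional
squares of the generations $0,\dots,L-\ell$. The left-hand sides add up to
\[
(1-\ordo(1))\,2\sqrt{\pi\lambda}\,(\cc\,b\log2-8)\,L .
\]
For a nonexceptional $S$, the first term on the right equals
$\int_S(\min\{U_{k+b},\eta\}-\min\{U_k,\eta\})$. By telescoping, these terms add
up to at most
\[
b\int_{S_0}\min\{U_L,\eta\}\le
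b\eta|W|+b(1+\eta)\int_{S_0\setminus W}(1-\e^{-U_L}).
\]
The second term charges only points with $\delta\ge aR/(2Kn)$. As
$a/\lambda\to+\infty$, such points belong to $W$. Moreover,
$\sum_{k\in\Z}\chi_K(2^ku)\le b+C_\eta$ for all $u>0$, with $C_\eta$ depending
only on $\eta$. So the second terms add up to at most
$(1+\eta)(b+C_\eta)|W|$. Altogether,
\[
(1-\ordo(1))\,2\sqrt{\pi\lambda}\,(\cc\,b\log2-8)\,L
\le(1+2\eta)(b+C_\eta)\,\mathcal E .
\]
For small $\eta$, large $b$, and small $\lambda$, this contradicts our
assumption, since $\cc'<\cc$. Thus \eqref{eq:step} holds.

By the continuity of $g$, every sufficiently small square $S\not\subset\Omega$
has $g(S)\le y_0$. Let $Z_k$ be the sum of $|S|g(S)^\lambda$ over the dyadic
squares $S\not\subset\Omega$ of side $2^{-k}$. For large $k$, it is finite and
nonincreasing, and \eqref{eq:step} gives $Z_k=\Ordo(2^{-\eps_0k})$. The domain
$\Omega$ is covered by its maximal dyadic squares $Q$. If $Q$ has side $2^{-k}$
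and parent $S$, then $S\not\subset\Omega$, and the part of \eqref{eq:I} over $Q$
is at most
\[
g(S)^\lambda\int_Q\dist(\cdot,\partial Q)^{-\eps}\le C2^{\eps k}|S|\,g(S)^\lambda .
\]
The finitely many large squares $Q$ make a finite contribution. The others
contribute at most $C\sum_k2^{\eps k}Z_{k-1}$, which is finite for
$\eps<\eps_0$.
\end{proof}

\subsection{From networks to domains}
A \emph{copy} of a triangle means its image under a translation and a positive
dilation. We work with triangles because moving the sides of a triangle slightly
inward, by any three amounts, produces a copy of it. Thus no area is wasted when
we make room for channels. Each of our triangles has a marked side, whose
midpoint we call its \emph{marked point}. Copies inherit the marking.

\begin{lem}\label{lem:tiles}
Let $\cc'>\cc$. There are a finite family $\mathcal F$ of marked triangles and
an integer $N\ge2$ with the following property. Each $T\in\mathcal F$ has a
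dissection into finitely many copies $T_j$ of members of $\mathcal F$, with
$|T_j|\le N^{-2}|T|$. On $\Gamma:=\bigcup_j\partial T_j$ there is a positive
function $\omega$, constant on $\partial T$ and on each open side of each $T_j$,
such that
\[
\int_\Gamma\omega\,|\diff z|\le\cc'|T|\log N,\qquad
\sum_j|T_j|\,d_j\le\cc'|T|\log N .
\]
Here $d_j$ is the distance between the marked points of $T_j$ and $T$, measured
along $\Gamma$ in the metric $|\diff z|/\omega$.
\end{lem}

\begin{proof}
Let $\eta>0$ be small. Call a direction \emph{admissible} if it is that of a
nonzero vector in $\{-q,\dots,q\}^2$. Let $\mathcal A$ be the family of lines
through points of $\Z^2$ in admissible directions. Two consecutive primitive
admissible vectors form a basis of $\Z^2$ (Farey fractions), and make an angle
$\Ordo(1/q)$. For large $q$, any segment with endpoints in $\Z^2$ can therefore
be replaced by a \emph{lattice path}, which follows lines of $\mathcal A$ and
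turns only at points of $\Z^2$. This path stays in the bounding rectangle of the
segment, and is at most $1+\eta$ times as long. We fix such a $q$.

Every cell of the arrangement $\mathcal A$ can be dissected into triangles with
admissible side directions. Indeed, vertical cuts through its vertices produce
trapezoids. Each trapezoid splits into such a triangle and a parallelogram,
either of which may be absent. The parallelogram has rational vertices, so it is
a union of small ones with an admissible diagonal. This gives a $\Z^2$-periodic
tiling of the plane. Up to copies, there are finitely many triangles with
admissible sides. We choose a representative of each with vertices in $\Z^2$,
mark a side, and let $\mathcal F$ consist of their dilates by a large integer
$N$. Each $T\in\mathcal F$ is then a union of tiles $T_j$, with
$|T_j|\le\frac12\le N^{-2}|T|$.

Fix a drainage network of some size $n$, with cost less than
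$(\cc+\eta)n^2\log n$. After a projection and a small perturbation, its vertices
lie in $[0,n-1]^2\cap n^{-j_0}\Z^2$ for some $j_0$. We drain a block of side
$n^k$ hierarchically, as in Proposition \ref{prop:limit}. At the levels
$j\ge j_0$ we use the dilate of our network by $n^j$, with its edges replaced by
lattice paths. At the lower levels we use any fixed lattice paths. After erasing
loops, we have a lattice path from each point of $\{0,\dots,n^k-1\}^2$ to the
origin. Let $m$ count the paths through a point. By the subadditivity of the
square root,
\begin{equation}\label{eq:block}
\int\sqrt m\,|\diff z|\le n^{2k}\big((1+\eta)(\cc+\eta)\log n^k+\Ordo(1)\big).
\end{equation}
Choose $k$ with $n^k\asymp N/\sqrt{\log N}$, and repeat this pattern with period
$n^k$.

Put $\omega:=N$ on $\partial T$ and on the horizontal and vertical lines through
$n^k\Z^2$. On the rest of $\Gamma$, put $\omega:=\max\{1,\sqrt m\}$. No open side
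of a tile contains a lattice point, so $\omega$ is constant on each such side,
after a change at finitely many points. Also $\omega\ge\sqrt m$, since
$m\le n^{2k}\le N^2$. The blocks which meet $T$ have total area
$(1+\ordo(1))|T|$. The lines where $\omega=N$ contribute
$\Ordo(N^2\sqrt{\log N})$ to $\int_\Gamma\omega|\diff z|$, and $\Gamma$ has length
$\Ordo(N^2)$. So \eqref{eq:block} gives the first estimate, for small $\eta$ and
large $N$.

For the second estimate, start at the marked point of a tile. Go to the lower
left corner of its unit square, and follow the path of that lattice point,
stopping early if $\partial T$ is reached. Then go to the marked point of $T$
along lines where $\omega=N$. The first and last stages have length $\Ordo(1)$
in the metric $|\diff z|/\omega$. The tiles of one unit square have total area
at most $1$. The middle stages therefore contribute at most
$\int_\Gamma(m/\omega)|\diff z|\le\int_\Gamma\sqrt m\,|\diff z|$ to
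$\sum_j|T_j|d_j$, and we use \eqref{eq:block} again.
\end{proof}

\begin{prop}\label{prop:lower}
Let $\cc''>\cc$. For all sufficiently small $\lambda>0$, there is a bounded
simply connected domain for which
$\mathcal I(2\cc''\sqrt{\pi\lambda},\lambda)=+\infty$.
\end{prop}

\begin{proof}
Fix the data of Lemma \ref{lem:tiles} for some $\cc'\in(\cc,\cc'')$. Put
$h:=\sqrt{\pi\lambda}$ and $\eps:=2\cc''h$. Constants may depend on the fixed
data, and we let $h\to0^+$.

{\sc Step I}: \emph{The domain}. Let $T\in\mathcal F$. Move each side of $T_j$
inward by $h\omega/2$, to get a closed triangle $T_j^-$. Move the sides of $T$
outward by $h\omega/2$, to get $T^+$. This leaves channels of width $h\omega$
along $\Gamma$, and
\begin{equation}\label{eq:loss}
|T^+|-\sum_j|T_j^-|=h\int_\Gamma\omega\,|\diff z|+\Ordo(h^2).
\end{equation}
Regard $\Gamma$ as a graph whose vertices are the corners and the marked points.
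Choose a spanning tree of shortest paths, for the metric $|\diff z|/\omega$,
from the marked point of $T$. At the middle of every edge outside the tree, block
the channel by a perpendicular segment. By planar duality, these segments, the
$T_j^-$, and $\partial T^+$ form a connected set. The component $O_T$ of its
complement which contains the tree is therefore simply connected.

The \emph{gate} of a marked triangle is the open segment of relative length $h$
in its marked side, centered at the marked point. For small $h$, the gates of
$T^+$ and of all the $T_j^-$ are free boundary arcs of $O_T$. We start with one
domain $O_T$. Each $T_j^-$ is a copy of $\tilde T^+$ for some
$\tilde T\in\mathcal F$. We place the corresponding copy of $O_{\tilde T}$ in
it, and open its gate. We continue in this way indefinitely. Each operation
glues two disjoint simply connected domains along a single arc. The resulting
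union $\Omega$ is thus bounded and simply connected.

{\sc Step II}: \emph{Hyperbolic distances}. In any generation, let $D_j$ be the
hyperbolic distance in $\Omega$ between the centers of the gates of $T^+$ and
$T_j^-$. We bound it by following the spanning tree. At a point of an edge whose
distance from the vertices exceeds $\sqrt h$, the domain contains a centered
rectangle of width $h\omega$ and length $\sqrt h$. The hyperbolic density is
then at most $(\pi+\ordo(1))/(h\omega)$ there. The rest of the route, including
the passages to the two gates, has length $\Ordo(\sqrt h)$ and stays at distance
at least $ch$ from $\partial\Omega$. Hence $D_j\le(\pi d_j+\ordo(1))/h$, that is,
$\lambda D_j\le h(d_j+\ordo(1))$, uniformly over all generations.

{\sc Step III}: \emph{Divergence}. Put $p_j:=|T_j|/|T|\le N^{-2}$. We expand to
first order in $h$, using \eqref{eq:loss} and Lemma \ref{lem:tiles}:
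\begin{align*}
\sum_j\Big(\frac{|T_j^-|}{|T^+|}\Big)^{1-\eps/2}\e^{-\lambda D_j}
&\ge1+h\Big(\cc''\sum_jp_j\log\frac1{p_j}
-\frac1{|T|}\int_\Gamma\omega|\diff z|-\sum_jp_jd_j+\ordo(1)\Big)\\
&\ge1+h\big(2(\cc''-\cc')\log N+\ordo(1)\big)\ge1 .
\end{align*}
Now fix $h$. For a triangle $\Delta$ of the construction, let $\rho_\Delta$ be
the hyperbolic distance from the pole of $g$ to the center of its gate. By the
triangle inequality, the sum of $|\Delta|^{1-\eps/2}\e^{-\lambda\rho_\Delta}$
over a generation does not decrease from one generation to the next. The channel
domain of $\Delta$ contains a disk near the gate, of radius comparable with the
diameter of $\Delta$, on which $g\ge c\,\e^{-\rho_\Delta}$. These disks are
disjoint, and each contributes at least
$c|\Delta|^{1-\eps/2}\e^{-\lambda\rho_\Delta}$ to \eqref{eq:I}, with $c$
depending on $h$. So the integral diverges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
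We show in Subsection \ref{ss:AB} that $\cc>0$. Propositions \ref{prop:upper}
and \ref{prop:lower}, combined with the criterion \eqref{eq:I}, give
\[
\frac1{4\pi(\cc'')^2}\le\frac{\Bsp(2-\eps)-(1-\eps)}{\eps^2}\le\frac1{4\pi(\cc')^2}
\]
for all small $\eps$, whenever $0<\cc'<\cc<\cc''$.
\end{proof}

\section{The drainage constant}\label{sec:constant}

\subsection{The upper bound in Theorem \ref{thm:C}}
We use the Peano basin (see \cite{RR}). Let $\tilde E(n)$ be the least cost of
draining the centers of the unit cells of a square of side $n$ to a given
corner. Then $E(n)\le\tilde E(n)+n^2$. In a square of side $2n$, drain the
quarter at the given corner to that corner, and the other three quarters to the
center. Then carry their total flux $3n^2$ along half of the diagonal. This
gives $\tilde E(2n)\le4\tilde E(n)+\sqrt6\,n^2$, and hence
$\cc\le\sqrt6/(4\log2)$.\qed

\subsection{The Ahlfors--Beurling inequality}\label{ss:AB}
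Consider a network of size $n$. Let $z$ be a point on an edge with flux $m$, and
let $\mathbf t$ be the unit tangent there, pointing downstream. The \emph{basin}
$A_z$ is the union of the unit squares centered at the leaves upstream, so that
$|A_z|=m$. The derivative of $\log|z-w|$ along the edge is
$k_z(w):=\re(\mathbf t/(z-w))$. We integrate from each leaf to the root, and
obtain
\begin{equation}\label{eq:calib}
\int_{\text{network}}\Big(\int_{A_z}k_z\Big)|\diff z|=n^2\log n+\Ordo(n^2).
\end{equation}
Define $r$ by $\pi r^2=m$. The set $D_z:=\{k_z>1/(2r)\}$ is the disk of radius
$r$ about $z-r\mathbf t$, and $\int_{D_z}k_z=\pi r=\sqrt{\pi m}$ by the mean
value property. As $|A_z|=|D_z|$, we have
\begin{equation}\label{eq:AB}
\sqrt{\pi m}-\int_{A_z}k_z=\int_{A_z\triangle D_z}\Big|k_z-\frac1{2r}\Big|\ge0 .
\end{equation}
This is the inequality of Ahlfors and Beurling \cite{AB}. Together with
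\eqref{eq:calib} and Proposition \ref{prop:limit}, it gives
$\cc\ge1/\sqrt\pi$. In Theorem \ref{thm:B}, this value corresponds exactly to
Kraetzer's coefficient $1/4$.

\subsection{Basins cannot remain round}
To finish the proof of Theorem \ref{thm:C}, suppose that $\cc=1/\sqrt\pi$. Take
networks of cost $(\pi^{-1/2}+\ordo(1))n^2\log n$, and fix a small $h>0$. Call a
point $z$ of a network \emph{round} if $|A_z\triangle D_z|\le hm$. At the other
points, \eqref{eq:AB} is at least $c(h)\sqrt m$. This follows by scaling to
$r=1$, since the area of $\{|k_z-\frac12|<u\}$ tends to $0$ with $u$. By
\eqref{eq:calib}, the points which are not round carry a cost of only
$\ordo(n^2\log n)$.

{\sc Step I}: \emph{Arcs of nearly constant flux}. Choose $\theta\in[0,1)$
uniformly at random, and cut the tree into arcs as follows. At a branch point,
let the incoming fluxes be $m'\le m-m'$. The lighter incoming edge ends its arc.
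The heavier one continues its arc, unless $\lfloor\theta+h^{-1}\log(\text{flux})\rfloor$
changes there. That happens with probability at most $\min\{1,2m'/(hm)\}$. On
each arc, the flux varies by a factor of at most $\e^h$. Let $M$ denote the
terminal flux of an arc. For some value of $\theta$, we have
\[
h\sum_{\text{arcs}}M\le hn^2+\sum_{\text{branch points}}\big(hm'+\min\{hm,2m'\}\big)
\le hn^2+\varrho(h)\sum_{\text{branch points}}m'\log\frac m{m'},
\]
where
\[
\varrho(h):=\sup_{u\ge2}\frac{h+\min\{hu,2\}}{\log u}\longrightarrow0
\qquad\text{as }h\to0^+ .
\]
For a fixed leaf, the sum of $\log(m/m')$ over the branch points where it
arrives by the lighter edge is at most $\log n^2$. Hence
\begin{equation}\label{eq:entropy}
h\sum_{\text{arcs}}M\le hn^2+2\varrho(h)\,n^2\log n .
\end{equation}

{\sc Step II}: \emph{The round part of an arc is short}. Take an arc with
terminal basin $A$, and scale so that $|A|=\pi$. Put
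$\Theta(z):=\int_A\e^{-|z-\cdot|^2}$, which has a bounded gradient. At a round
point $z$ of the arc, $A$ differs from the unit disk about $z-\mathbf t$ by a set
of area $\Ordo(h)$. At such a point,
\[
\Theta(z)=\Theta_0+\Ordo(h),\qquad\partial_{\mathbf t}\Theta(z)=-\Theta_1+\Ordo(h),
\]
with absolute constants $\Theta_0,\Theta_1>0$. We integrate the derivative along
the arc, between its first and last round points. For small $h$, this shows that
the round part has length at most $Ch$ plus $C$ times the length of the rest.
After scaling back, the cost of the round part is at most $ChM$ plus $C$ times
the cost of the rest, with an absolute constant $C$.

We sum over the arcs and use \eqref{eq:entropy}. The total cost is at most
$(C\varrho(h)+\ordo(1))\,n^2\log n$, which is a contradiction when $h$ is small.
Hence $\cc>1/\sqrt\pi$, and Theorem \ref{thm:C} is proved.\qed

\begin{thebibliography}{99}

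\bibitem{AB} L. Ahlfors and A. Beurling, \emph{Conformal invariants and
function-theoretic null-sets}, Acta Math. \textbf{83} (1950), 101--129.

\bibitem{BH} A. Baranov and H. Hedenmalm, \emph{Boundary properties of Green
functions in the plane}, Duke Math. J. \textbf{145} (2008), 1--24.

\bibitem{BS} D. Beliaev and S. Smirnov, \emph{Random conformal snowflakes},
Ann. of Math. (2) \textbf{172} (2010), 597--615.

\bibitem{BCM} M. Bernot, V. Caselles, and J.-M. Morel, \emph{Optimal
transportation networks}, Lecture Notes in Math. 1955, Springer, 2009.

\bibitem{BIPS} I. Binder, O. Ivrii, I. Prause, and S. Smirnov, \emph{Brennan's
conjecture and the universal integral means spectrum}, arXiv:2610.23853.

\bibitem{CM} L. Carleson and N. G. Makarov, \emph{Some results connected with
Brennan's conjecture}, Ark. Mat. \textbf{32} (1994), 33--62.

\bibitem{DH} R. Debnath and H. Hedenmalm, \emph{Dirichlet symbols and the
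nonlinear wave equation}, arXiv:2608.04666.

\bibitem{Gil} E. N. Gilbert, \emph{Minimum cost communication networks}, Bell
System Tech. J. \textbf{46} (1967), 2209--2227.

\bibitem{Hed20} H. Hedenmalm, \emph{Bloch functions, asymptotic variance, and
geometric zero packing}, Amer. J. Math. \textbf{142} (2020), 267--321.

\bibitem{Hed26} H. Hedenmalm, \emph{Geometric folding and maximal asymptotic
variance}, arXiv:2611.09697.

\bibitem{JM} P. W. Jones and N. G. Makarov, \emph{Density properties of harmonic
measure}, Ann. of Math. (2) \textbf{142} (1995), 427--455.

\bibitem{Kr} P. Kraetzer, \emph{Experimental bounds for the universal integral
means spectrum of conformal maps}, Complex Variables Theory Appl. \textbf{31}
(1996), 305--309.

\bibitem{Mak} N. G. Makarov, \emph{Fine structure of harmonic measure},
St. Petersburg Math. J. \textbf{10} (1999), 217--268.

\bibitem{OAI1} OpenAI, \emph{Brennan's conjecture and sharp inverse-square
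integral means}, preprint, September 24, 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{A strict inverse-first-power bound for univalent
functions}, preprint, September 24, 2026, github.com/openai/math.

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps},
Springer, 1992.

\bibitem{RR} I. Rodr\'iguez-Iturbe and A. Rinaldo, \emph{Fractal river basins},
Cambridge University Press, 1997.

\bibitem{Sha} J. H. Shapiro, \emph{Composition operators and classical function
theory}, Springer, 1993.

\end{thebibliography}

\end{document}
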